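\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem*{thmnn}{Theorem}
\newtheorem*{mt}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\geo}{\mathcal{S}}
\newcommand{\PF}{\mathbb{P}^1(F)}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\title{Lower Bounds for Eigenfunctions along Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $u$ be an $L^2$-normalized Laplace eigenfunction of eigenvalue $\frac14+t^2$ on a compact hyperbolic surface, or a Hecke--Maass cusp form for $SL_2(\Z)$. We prove that the $L^2$ norm of $u$ on a fixed geodesic segment is at least $(\log t)^{-4}$ once $t$ is large. The only exceptions are the geodesics whose reflection generates a discrete group together with the lattice, and on these infinitely many eigenfunctions vanish. No subsequence of eigenfunctions is discarded. Adding a subexponential bound for curved arcs, we determine the analytic curves on these surfaces which are good in the sense of Toth and Zelditch, and those which lie in infinitely many nodal sets.
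\end{abstract}

\maketitle

Let $\HH$ be the hyperbolic plane, let $G=PGL_2(\R)$ be its full group of isometries, and let $\Gamma$ be a lattice in $G^0=PSL_2(\R)$. We consider $\Gamma$-invariant functions $u$ on $\HH$ with
\[\Delta u=\left(\tfrac14+t^2\right)u,\qquad \int_{\Gamma\backslash\HH}|u|^2=1,\]
where $\Delta$ is the positive Laplacian and $t$ is large. Throughout, either $\Gamma$ is cocompact and $u$ is an arbitrary eigenfunction, or $\Gamma=PSL_2(\Z)$ and $u$ is a Hecke--Maass cusp form. Our subject is how small $u$ can be on a fixed curve $C$. Bourgain and Rudnick \cite{BR1} studied which curves can lie in the nodal sets of eigenfunctions of arbitrarily large eigenvalue, and settled this question on the flat two-torus. Toth and Zelditch \cite{TZ1} call an analytic curve \emph{good} if $\|u\|_{L^2(C)}\geq e^{-O(t)}$ for all large $t$, and they show that $u$ has $O(t)$ zeros on a good curve. This leaves the problem of deciding which curves are good.

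There is one visible obstruction. Call a geodesic in $\HH$ a \emph{mirror} if the group $\langle\Gamma,r\rangle$ generated by $\Gamma$ and the reflection $r$ in the geodesic is discrete. There are then infinitely many eigenfunctions which transform under this group by the orientation character, and all of them vanish on the mirror. Infinitely many others are invariant, and have vanishing normal derivative there. For the modular group the mirrors are the axes of the reflections in $PGL_2(\Z)$, and these are the odd and the even forms. We show that there is no other obstruction. The following is a consequence of the Main Theorem, which is stated in section 4 and applies to isometries other than reflections as well.

\begin{cor}
Let $\beta$ be a segment of positive length on a geodesic which is not a mirror. Then every $u$ with $t\geq t_0(\Gamma,\beta)$ satisfies
\[\|u\|_{L^2(\beta)}\geq(\log t)^{-4}\qquad\text{and}\qquad \|t^{-1}\partial_nu\|_{L^2(\beta)}\geq(\log t)^{-4},\]
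where $\partial_n$ is the normal derivative.
\end{cor}

\begin{cor}
Let $C\subset\HH$ be a compact regular real-analytic arc which is not contained in a mirror. For each $c>0$, every $u$ with $t\geq t_0(\Gamma,C,c)$ satisfies $\|u\|_{L^2(C)}\geq e^{-ct}$ and has $O_C(t)$ zeros on $C$. Thus an analytic arc is good if and only if it is not contained in a mirror, and only arcs of mirrors lie in nodal sets of arbitrarily large eigenvalue.
\end{cor}

For comparison, the local Weyl law shows that the two norms in Corollary 1 have mean square of order $1$ over the spectrum. So only the power of the logarithm is open to improvement. The quantum ergodic restriction theorems of Toth and Zelditch \cite{TZ2} and of Dyatlov and Zworski \cite{DZ1} give a lower bound of order $1$ on curves satisfying an asymmetry condition, but only along a subsequence of density one; see \cite{TZ3} for the consequences for nodal sets. Results for every eigenfunction have been proved for special curves. Jung \cite{Jung} treats geodesic circles and closed horocycles, and Ghosh, Reznikov and Sarnak \cite{GRS} obtain sharp lower bounds on the modular surface for closed horocycles, and for even forms on the mirrors themselves.

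The closest earlier result for general curves is the following one from \cite{GZ}.

\begin{thmnn}[Galkowski and Zelditch]
Let $C$ be a smooth curve on a compact negatively curved surface. There is $c>0$ such that all normalized eigenfunctions of large frequency $t$ satisfy
\[\|u\|_{L^2(C)}+\|t^{-1}\partial_nu\|_{L^2(C)}\geq c.\]
\end{thmnn}

This holds on mirrors too, where either term can be zero. Corollary 1 bounds each term separately. We know of no earlier lower bound, even by a negative power of $t$, for the restriction of every eigenfunction to a general geodesic segment.

As to notation, we write $h=1/t$. Constants implied by $\ll$ and $O(\cdot)$ may depend on $\Gamma$ and on any curves, symbols and isometries that have been fixed, but never on $t$. The symbol $O(h^\infty)$ means $O_N(h^N)$ for every $N$. Identities between measurable maps hold almost everywhere, and $\Prob(Y)$ is the space of probability measures on $Y$.

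\section{Connections with Reflections and Dense Subgroups}

Suppose first that $u$ vanishes identically on $\beta$. Then $u+u\circ r$ has zero Cauchy data on $\beta$, so it vanishes everywhere. Hence $u^2$ is invariant under $\langle\Gamma,r\rangle$. If this group is not discrete then its closure contains $G^0$, and $u$ is constant. Our task is to make this argument stable, and there are two difficulties.

The first is that a fixed finite set of isometries is much too coarse to be compared with the wavelength $h$. We need an approximate symmetry at distance about $h$ from the identity, written as a short word in the given ones. Iterated commutators provide this, as in the Solovay--Kitaev algorithm \cite{DN} and in Dolgopyat's work on compact group extensions \cite{Dol}. The length of the word is the source of the power of $\log t$.

The second difficulty is more serious. If $u$ is only logarithmically small on $\beta$, unique continuation is of no use. We learn that $u+u\circ r$ is small only in phase space, along the geodesics which cross $\beta$. The approximate symmetries therefore form a pseudogroup on the space of geodesics, in which long words have small domains. Density of $\langle\Gamma,r\rangle$ supplies words close to the identity, but such a word may well move its domain off itself, and then no commutators can be formed.

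We show in section 3.1 that words with a common domain are nevertheless dense near the identity. If they were not, the pseudogroup would be amenable, and would admit an equivariant map to the measures on the projective line over another local field. A rigidity argument excludes such a map. This is a version, for a generator known only on an open set, of the theorem of Carri\`ere and Ghys \cite{CG} that dense subgroups of $PSL_2(\R)$ give non-amenable equivalence relations. The use of boundary maps goes back to Furstenberg, Margulis and Zimmer \cite{Zim}. We classify them in the manner of Bader and Furman \cite{BF}, and the magnification argument of Lemma 2 is of the kind used by Mostow and Sullivan \cite{Sul}.

For curved arcs, Corollary 2 has a different and easier source. A complexified curved arc sees an open set in phase space. This observation is due to El-Hajj and Toth \cite{ET}, who used it for quantum ergodic eigenfunctions of plane domains, and we adapt it in section 4.

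\section{Preliminaries}

Let $\geo$ be the space of oriented geodesics in $\HH$, that is, of ordered pairs of distinct points of $\partial\HH$. The map $\pi(x)=(x\infty,x0)$ identifies $\geo$ with $G/A$, where $A$ is the diagonal subgroup. Let $a_s\in A$ be the map $z\mapsto e^sz$. We fix a left-invariant Riemannian metric $d$ on $G$, and write $|g|=d(g,1)$ for $g\in G^0$. Let $\g$ be the Lie algebra of $G$. We use four standard properties of a lattice $\Gamma$, for which see \cite{Zim} and \cite{BF}.
\begin{itemize}
\item[(L1)] The group $\Gamma$ is finitely generated, is not virtually solvable, and acts irreducibly on $\g$. Hence a closed subgroup of $G$ containing $\Gamma$ either is discrete or contains $G^0$.
\item[(L2)] The geodesic flow on $\Gamma\backslash G^0$ is ergodic, and the axes of the hyperbolic elements of $\Gamma$ are dense in $\geo$.
\item[(L3)] If $\Gamma$ acts by isometries on a separable metric space $Y$, every measurable $\Gamma$-equivariant map $\geo\to Y$ is constant. In particular $\Gamma$ is ergodic on $\geo$.
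\item[(L4)] If $\Gamma$ acts by homeomorphisms on a compact metric space $Y$, there is a measurable $\Gamma$-equivariant map $\partial\HH\to\Prob(Y)$.
\end{itemize}

For our eigenfunctions we need only the crude upper bounds
\begin{equation}\label{crude}
\sup_{\HH}\left(|u|+|h\nabla u|\right)\ll t,\qquad \int_{B(z,1)}\left(|u|^2+|h\nabla u|^2\right)\ll e^{\operatorname{dist}(z,i)}.
\end{equation}
The factor on the right accounts for the wrapping of a ball around the cusp.

For $a\in C_c^\infty(T^*\HH)$ let $\Op(a)$ be a semiclassical quantization of $a$ with compactly supported kernel. Every sequence of eigenfunctions with $t\to\infty$ has a subsequence along which $\|\Op(a)u\|_2^2\to\int|a|^2\,d\mu$ for all $a$, where $\mu$ is a measure on the unit cotangent bundle $S^*\HH$. Our one deep input is that
\begin{equation}\label{full}
\text{every such $\mu$ gives positive mass to every nonempty open subset of $S^*\HH$.}
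\end{equation}
For cocompact $\Gamma$ this is the theorem of Dyatlov and Jin \cite{DJ}, applied to a torsion-free subgroup of finite index. For Hecke--Maass forms $\mu$ is a positive multiple of Liouville measure, by Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou}.

Now fix a sequence of eigenfunctions $u$ with $t\to\infty$, and a sequence of numbers $\varepsilon\to0$ with $\varepsilon\geq h$. We suppress the index. Let $v$ be any sequence of solutions of $\Delta v=(\frac14+t^2)v$ on $\HH$, with the same $t$, which is bounded in $L^2_{\rm loc}$. Call $q\in T^*\HH$ \emph{quiet} for $v$ if $\|\Op(a)v\|_2\ll\varepsilon$ for some $a$ with $a(q)\neq0$. The elliptic estimate and propagation of singularities \cite[Appendix E]{DZ2} give the following.
\begin{itemize}
\item All points off $S^*\HH$ are quiet.
\item We have $\|Pv\|_2\ll\varepsilon$ uniformly for $P$ in any bounded family of compactly supported pseudodifferential operators which are microlocalized in a fixed compact set of quiet points.
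\item The quiet points of $S^*\HH$ form an open set invariant under the geodesic flow.
\end{itemize}
The last set corresponds to an open set $Q(v)\subset\geo$. Clearly $Q(v+v')\supset Q(v)\cap Q(v')$, and $Q(v\circ g)=g^{-1}Q(v)$ for $g\in G$.

Define the open set
\[U(g):=Q(u\circ g-u)\cup Q(u\circ g+u),\]
on which $g$ is an approximate symmetry of $u$ up to sign. For signs $\epsilon_1,\epsilon_2$ we have
\begin{equation}\label{cocycle}
u\circ g_1g_2-\epsilon_1\epsilon_2u=(u\circ g_1-\epsilon_1u)\circ g_2+\epsilon_1(u\circ g_2-\epsilon_2u),
\end{equation}
and also $u\circ g^{-1}\pm u=\pm(u\circ g\pm u)\circ g^{-1}$. Therefore
\begin{equation}\label{domains}
U(\gamma)=\geo\ \text{ for }\gamma\in\Gamma,\qquad U(g^{-1})=gU(g),\qquad U(g_1g_2)\supset U(g_2)\cap g_2^{-1}U(g_1).
\end{equation}

\section{Proof of Theorem}

We keep the sequences $u$ and $\varepsilon$, and assume throughout this section that $g_0\in G$ is such that
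\[U(g_0)\neq\emptyset\qquad\text{and}\qquad\Lambda:=\langle\Gamma,g_0\rangle\text{ is not discrete.}\]
Our aim is a lower bound for $\varepsilon$. The first half of the argument uses nothing about $u$ beyond \eqref{domains}.

\subsection{Boundary Maps}

\begin{lemma}
There are a local field $F$ and a homomorphism $\sigma:\Lambda\to PGL_2(F)$ such that $\sigma(\Gamma)$ has no finite orbit in $\PF$, and such that for some elliptic element $k\in\Lambda\cap G^0$ the eigenvalues of $\sigma(k)$ lie in $F$ and have different absolute values.
\end{lemma}

\begin{proof}
By (L1), the finitely generated group $\Lambda\cap G^0$ is dense in $G^0$. By Selberg's lemma it has a torsion-free subgroup of finite index, which is again dense. The elliptic elements form an open set, so $\Lambda$ contains an elliptic element $k$ of infinite order. The ratio $\omega$ of its eigenvalues is not a root of unity. These eigenvalues and the entries of matrices representing generators of $\Lambda$ lie in a finitely generated subfield of $\C$. By Tits \cite[Lemma 4.1]{Tits}, this field embeds in a local field $F$ with $|\omega|_F\neq1$. Let $\sigma$ be the induced injection. A finite orbit of $\sigma(\Gamma)$ would make $\Gamma$ virtually solvable.
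\end{proof}

We let $\Lambda$ act on $\PF$ through $\sigma$. Recall that $PGL_2(F)$ acts simply transitively on the space $T$ of ordered triples of distinct points of $\PF$, and that the orbit maps are homeomorphisms.

\begin{lemma}
Let $\psi:\partial\HH\to\PF$ be a measurable $\Gamma$-equivariant map whose fibers have measure zero. Then there is no open interval $I\neq\emptyset$ on which $\psi\circ g_0=\sigma(g_0)\psi$.
\end{lemma}

\begin{proof}
Suppose that $I$ exists. Call $g\in G$ a \emph{symmetry on} an open interval $J$ if $\psi\circ g=\theta\psi$ on $J$ for some $\theta\in PGL_2(F)$. This $\theta$ is unique, since the fibers of $\psi$ are null.

Symmetries pass to limits. Suppose that $g_n\to g$, that $\psi\circ g_n=\theta_n\psi$ on $J_n$, and that each point of $J$ lies in $J_n$ for all large $n$. By Lusin's theorem $\psi\circ g_n\to\psi\circ g$ in measure, and so almost everywhere along a subsequence. Choose three typical points of $J$ at which $\psi$ takes distinct values and $\psi\circ g$ does too. Simple transitivity shows that $\theta_n$ converges along the subsequence, say to $\theta$, and then $\psi\circ g=\theta\psi$ on $J$. By uniqueness the whole sequence $\theta_n$ converges.

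It follows that the symmetries on the whole circle form a closed subgroup $L\supset\Gamma$, and that $g\mapsto\theta$ is a continuous homomorphism on $L$. We shall prove that $g_0\in L$. This homomorphism then agrees with $\sigma$ on $\Gamma$ and at $g_0$, and hence on $\Lambda$. That is a contradiction, because $k$ lies in a compact subgroup of $L$ while the powers of $\sigma(k)$ are unbounded.

We first magnify $g_0$. By the ergodic theorem, for almost every $x\in G$ each of the orbits $\Gamma xa_s$ and $\Gamma g_0xa_s$, $s>0$, spends more than two thirds of its time in a fixed compact set. Choose such an $x$ with $x\infty\in I$. There are $s_n\to\infty$ and $\gamma_n,\gamma_n'\in\Gamma$ for which the limits
\[y=\lim\gamma_n^{-1}xa_{s_n},\qquad y'=\lim\gamma_n'g_0xa_{s_n}\]
exist. The complement of $a_{-s_n}x^{-1}I$ shrinks to $0$, so the complement of $\gamma_n^{-1}I$ shrinks to the point $y0$. The element $\eta_n=\gamma_n'g_0\gamma_n$ is a symmetry on $\gamma_n^{-1}I$, and $\eta_n\to\eta:=y'y^{-1}$. Hence $\eta\in L$. If $\eta_n=\eta$ for some $n$, then $g_0\in L$. If $L$ is not discrete, then $g_0\in G^0\eta\subset L$ by (L1). So it remains to show that $L$ is not discrete when $\eta_n\neq\eta$ for all $n$.

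Write $\eta^{-1}\eta_n=\exp(c_nX_n)$ with $|X_n|=1$ and $0<c_n\to0$, and pass to a subsequence with $X_n\to X$. This element is a symmetry on $\gamma_n^{-1}I$. Fix an interval $J$ whose closure avoids $y0$. For small fixed $s>0$ and large $n$, the powers $\exp(mc_nX_n)$ with $0\leq m\leq s/c_n$ keep $J$ inside $\gamma_n^{-1}I$, so they are all symmetries on $J$. In the limit, $\exp(sX)$ is a symmetry on $J$ for all small $s>0$.

We now magnify this flow. Choose a new $x$, with $x\infty$ a point of $J$ not fixed by the flow, and new $s_n\to\infty$ and $\gamma_n\in\Gamma$ such that $\gamma_n^{-1}xa_{s_n}$ converges. The lower left entry of $\Ad(x^{-1})X$ is nonzero, and $\Ad(a_{-s_n})$ multiplies it by $e^{s_n}$. Thus $Y_n=\Ad(\gamma_n^{-1})X$ tends to infinity, and we may assume that $Y_n/|Y_n|\to Y$. For any $s>0$ and large $n$,
\[\exp\left(sY_n/|Y_n|\right)=\gamma_n^{-1}\exp\left(sX/|Y_n|\right)\gamma_n\]
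is a symmetry on $\gamma_n^{-1}J$, whose complement shrinks to a point. So $\exp(sY)\in L$ for all $s>0$, as required.
\end{proof}

\begin{lemma}
There is no measurable $\Gamma$-equivariant map $\phi:\geo\to\Prob(\PF)$ such that $\phi(g_0\xi)=\sigma(g_0)\phi(\xi)$ on $U(g_0)$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ exists. If $\sigma(\Gamma)$ is relatively compact, it preserves a metric on the compact space $\Prob(\PF)$. By (L3), $\phi$ is then a constant measure, which must be fixed by all of $\sigma(\Lambda)$. A measure fixed by $\sigma(k)$ is supported on the two fixed points of $\sigma(k)$. So $\sigma(\Gamma)$ has a finite orbit, contrary to Lemma 1. We may therefore assume that $\sigma(\Gamma)$ is not relatively compact.

We claim that for any measurable $\Gamma$-equivariant $m:\geo\to\Prob(\PF)$, the support of $m(\xi)$ has at most two points for almost every $\xi$. Otherwise the restriction of $m(\xi)^{\otimes3}$ to $T$ is nonzero, almost everywhere by ergodicity. Identify $T$ with $PGL_2(F)$, and convolve this measure on the right with a fixed probability density. This gives a $\Gamma$-equivariant map from $\geo$ to $L^1(PGL_2(F))\setminus\{0\}$, where $\Gamma$ acts by left translation. The map is constant by (L3). But the stabilizer of a nonzero integrable function is compact. This proves the claim.

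Take $\nu:\partial\HH\to\Prob(\PF)$ as in (L4), and apply the claim to
\[m(b,b')=\tfrac13\left(\nu(b)+\nu(b')+\phi(b,b')\right).\]
If $\nu(b)$ had two atoms for a set of $b$ of positive measure, then by Fubini's theorem almost every $\nu(b')$ would be supported in one fixed pair of points, and $\sigma(\Gamma)$ would have a finite orbit. So $\nu(b)$ is the point mass at some $\psi(b)$. If a fiber of $\psi$ had positive measure, the invariant set $\{\psi(b)=\psi(b')\}$ would have full measure, and $\psi$ would be constant. This is excluded in the same way. Hence $\psi$ satisfies the hypotheses of Lemma 2, and
\[\phi(b,b')=c\,\delta_{\psi(b)}+(1-c)\,\delta_{\psi(b')},\]
where $c$ is constant by ergodicity. By symmetry we may suppose that $c>0$.

Choose intervals with $I\times I'\subset U(g_0)$. For almost every $(b,b')\in I\times I'$, the point $\sigma(g_0)\psi(b)$ is an atom of $\phi(g_0b,g_0b')$, so it equals $\psi(g_0b)$ or $\psi(g_0b')$. For each $b$, the second alternative holds only for a null set of $b'$. So $\psi\circ g_0=\sigma(g_0)\psi$ on $I$, contrary to Lemma 2.
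\end{proof}

\begin{lemma}
There are a nonempty open set $V_0\subset\geo$ and elements $g_j\in\Lambda\setminus\{1\}$, $j\geq1$, such that $g_j\to1$ and $V_0\subset U(g_j)$ for all $j$.
\end{lemma}

\begin{proof}
Put $\widetilde U(g)=\pi^{-1}U(g)\subset G$, and write $\widetilde U(g_0)$ as an increasing union of compact sets $K_n$. Let $\sim_n$ be the equivalence relation on $G$ generated by $x\sim_n\gamma x$ for $\gamma\in\Gamma$ and all $x$, and by $x\sim_ng_0x$ for $x\in K_n$. Choose $\rho_n>0$ such that $B(x,\rho_n)\subset\widetilde U(g_0)$ for all $x\in K_n$. Since left translations are isometries, \eqref{domains} shows that
\begin{equation}\label{ball}
x\sim_ngx\quad\Longrightarrow\quad B(x,\rho_n)\subset\widetilde U(g),
\end{equation}
however long the chain from $x$ to $gx$ may be.

Suppose that for some $n$ a class of $\sim_n$ contains infinitely many $\Gamma$-orbits. Each of these orbits meets the compact set $K_n\cup g_0K_n$, so the class contains a sequence of distinct points $y_j$ converging to some $y$. By \eqref{ball}, the elements $g_j=y_{j+1}y_j^{-1}$ with $j$ large and the set $V_0=\pi(B(y,\rho_n/2))$ are as required.

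Suppose instead that every class of every $\sim_n$ is a finite union of $\Gamma$-orbits. Using a fundamental domain, choose a measurable $\Gamma$-equivariant map $\phi_0:G\to\Prob(\PF)$. Let $\phi_n(x)$ be the average of $\sigma(g)^{-1}\phi_0(gx)$ over the finitely many cosets $\Gamma g\subset\Lambda$ with $gx\sim_nx$. Then $\phi_n$ is measurable and $\Gamma$-equivariant, and $\phi_n(g_0x)=\sigma(g_0)\phi_n(x)$ for $x\in K_n$.

The measurable maps $G\to\Prob(\PF)$ form a weak-$*$ compact convex subset of the dual of $L^1(G,C(\PF))$. Consider the closed convex subset of those $\phi$ which are $\Gamma$-equivariant and satisfy $\phi(g_0x)=\sigma(g_0)\phi(x)$ on $\widetilde U(g_0)$. It contains every limit point of the $\phi_n$, so it is not empty. The abelian group $A$ acts on it by right translation, because $\widetilde U(g_0)$ is right $A$-invariant. By the Markov--Kakutani theorem there is a fixed point. This descends to $G/A=\geo$ and contradicts Lemma 3.
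\end{proof}

\begin{prop}
There is a nonempty open set $V\subset\geo$ such that the closure of $\{g:V\subset U(g)\}$ contains a neighborhood of the identity in $G$.
\end{prop}

\begin{proof}
Write the elements of Lemma 4 as $g_j=\exp(c_jX_j)$ with $|X_j|=1$ and $0<c_j\to0$, and assume that $X_j\to X$. Translation along a geodesic $\xi$ splits $\g$ into three eigenlines. For each of the three, the $\xi$ for which $X$ has zero component in that line form a proper analytic subset of $\geo$, since $G^0$ acts irreducibly on $\g$. By (L2) there is a hyperbolic $\gamma\in\Gamma$ whose axis $\xi$ lies in $V_0$ and avoids these subsets. The eigenvalues of $\Ad(\gamma)$ are distinct, so the vectors $Z_i=\Ad(\gamma^i)X$, $i=0,1,2$, form a basis of $\g$.

Put $g_{j,i}=\gamma^ig_j\gamma^{-i}$. Then $U(g_{j,i})\supset\gamma^iV_0$, and each $\gamma^iV_0$ contains $\xi$. So there is a neighborhood $V_1$ of $\xi$ which lies in all the sets $U(g_{j,i}^{\pm1})$ for large $j$. Choose a smaller neighborhood $V$ and a neighborhood $W$ of the identity with $WV\subset V_1$. For small real $s_0,s_1,s_2$ consider the word
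\[g_{j,0}^{m_0}\,g_{j,1}^{m_1}\,g_{j,2}^{m_2},\qquad m_i=\lfloor s_i/c_j\rfloor.\]
For large $j$ all its terminal subwords lie in $W$, so its domain $U(\cdot)$ contains $V$ by \eqref{domains}. As $j\to\infty$ it converges to $\exp(s_0Z_0)\exp(s_1Z_1)\exp(s_2Z_2)$, and these products fill a neighborhood of the identity.
\end{proof}

Proposition 1 is purely qualitative. We shall use it only to select one finite set of isometries.

\subsection{Commutators}

Choose $p\in C_c^\infty(T^*\HH)$, not identically zero on $S^*\HH$, and $0<\rho\leq1$ with two properties. The ball $|g|\leq\rho$ should lie in the neighborhood given by Proposition 1. The geodesics through $x(\operatorname{supp}p\cap S^*\HH)$, for $|x|\leq\rho$, should lie in a compact subset of $V$. For $g\in G^0$ and $s\geq0$ put
\[N_s(g):=\min_{\pm}\ \sup_{|x|\leq s}\left\|\Op(p)\big((u\circ g\pm u)\circ x\big)\right\|_2.\]
This is increasing in $s$. Since $|gx|\leq|g|+|x|$, the identity \eqref{cocycle} and the one following it give
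\begin{equation}\label{subadd}
N_s(g_1g_2)\leq N_{s+|g_2|}(g_1)+N_s(g_2),\qquad N_s(g^{-1})\leq N_{s+|g|}(g).
\end{equation}
We may assume that $V$ is connected. The open sets $Q(u\circ g-u)$ and $Q(u\circ g+u)$ are disjoint, because $Q(u)=\emptyset$ by \eqref{full}. So if $V\subset U(g)$ then $V$ lies in one of them, and the elliptic estimate gives
\begin{equation}\label{start}
N_\rho(g)\ll_g\varepsilon.
\end{equation}

The next lemma is the Solovay--Kitaev recursion \cite{DN}, with the domains kept track of.

\begin{lemma}
For each $n\geq0$ and each $y$ with $|y|\leq\rho$, there is $g\in G^0$ such that
\[d(g,y)\leq\exp\left(-(3/2)^n\right)\qquad\text{and}\qquad N_0(g)\ll5^n\varepsilon,\]
with an implied constant independent of $n$ and $y$.
\end{lemma}

\begin{proof}
The bracket $\bigwedge^2\g\to\g$ is an isomorphism, and in dimension three every bivector is the product of two orthogonal vectors of equal length. So every $X\in\g$ equals $[Y,Z]$ for some $Y,Z$ with $|Y|,|Z|\ll|X|^{1/2}$.

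Let $C_1\geq1$ be a large constant, let $\delta_0$ be small, and define
\[\delta_{n+1}=C_1\delta_n^{3/2},\qquad s_0=\rho,\qquad s_{n+1}=s_n-C_1\delta_n^{1/2}.\]
Then $C_1^2\delta_n=(C_1^2\delta_0)^{(3/2)^n}$. If $\delta_0$ is small enough, we have $\delta_n\leq\exp(-(3/2)^n)$ and $s_n>0$ for all $n$. We show by induction that every $y$ with $|y|\leq\rho$ lies within $\delta_n$ of some $g$ with $N_{s_n}(g)\leq5^nC_2\varepsilon$. For $n=0$, Proposition 1 provides a finite $\delta_0$-net of elements satisfying \eqref{start}, and this fixes $C_2$.

Given $y$, take such a $g$ at stage $n$, and write $g^{-1}y=\exp[Y,Z]$ with $|Y|,|Z|\ll\delta_n^{1/2}$. Let $g_1$ and $g_2$ be the approximations at stage $n$ to $\exp Y$ and $\exp Z$. Put $g'=gg_1g_2g_1^{-1}g_2^{-1}$. The Baker--Campbell--Hausdorff formula gives
\[d(g',y)=d\left(g_1g_2g_1^{-1}g_2^{-1},\exp[Y,Z]\right)\leq C_1\delta_n^{3/2}.\]
As $|g_1|,|g_2|\ll\delta_n^{1/2}$, the inequalities \eqref{subadd} give
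\[N_{s_{n+1}}(g')\leq N_{s_n}(g)+2N_{s_n}(g_1)+2N_{s_n}(g_2)\leq5^{n+1}C_2\varepsilon.\qedhere\]
\end{proof}

Let $\kappa=\log5/\log(3/2)=3.969\ldots$.

\begin{prop}
The sequence $\varepsilon(\log t)^\kappa$ does not tend to zero.
\end{prop}

\begin{proof}
Suppose that it does. Fix a nonzero $X\in\g$, and apply Lemma 5 to $y=\exp(hX)$, with the least $n$ such that $(3/2)^n\geq2\log t$. We obtain $g$, depending on $t$, with
\[d(g,y)\leq h^2,\qquad N_0(g)\ll\varepsilon(\log t)^\kappa\to0.\]
By the gradient bound in \eqref{crude}, we have $u\circ g-u\circ y=O(h)$ in $L^2_{\rm loc}$. Pullback by $\exp(hX)$ is a semiclassical pseudodifferential operator with principal symbol $e^{i\ell}$, where $\ell(z,\zeta)$ is the pairing of the covector $\zeta$ with the Killing field of $X$ at $z$. So for one choice of sign, along a subsequence,
\[\left\|\Op\big(p\,(e^{i\ell}\pm1)\big)u\right\|_2\to0.\]
By \eqref{full}, $p\,(e^{i\ell}\pm1)$ vanishes on $S^*\HH$. Thus $\ell$ is constant on an open subset of $S^*\HH$, and by analyticity on all of it. This is impossible, since $\ell$ is odd in $\zeta$ and not zero.
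\end{proof}

\section{The Main Theorem and its Corollaries}

The work of section 3 amounts to the following statement: an eigenfunction has no approximate symmetries, in any part of phase space, other than those which are compatible with a discrete group.

\begin{mt}
Let $g_0\in G$ be such that $\langle\Gamma,g_0\rangle$ is not discrete. Let $a\in C_c^\infty(T^*\HH)$ be not identically zero on $S^*\HH$, and let $M>\log5/\log(3/2)$. Then every $u$ with $t\geq t_0(\Gamma,g_0,a,M)$ satisfies, for both signs,
\[\left\|\Op(a)(u\circ g_0\pm u)\right\|_2\geq(\log t)^{-M}.\]
\end{mt}

\begin{proof}
Otherwise there is a sequence of counterexamples with $t\to\infty$. Take $\varepsilon=(\log t)^{-M}$. Then $U(g_0)\neq\emptyset$ and $\varepsilon(\log t)^\kappa\to0$, contrary to Proposition 2.
\end{proof}

To pass to restrictions we need an estimate for the Cauchy problem at directions transverse to $\beta$. Such estimates are standard, and we prove the weak form which suffices here.

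\begin{lemma}
Let $\beta$ be a geodesic segment, let $r$ be the reflection in its geodesic, and let $\eta>0$. There is $a\in C_c^\infty(T^*\HH)$, not identically zero on $S^*\HH$, with the following property. If $v=u\pm u\circ r$, if $h\leq\delta\leq1$, and if $\|v\|_{L^2(\beta)}+\|h\partial_nv\|_{L^2(\beta)}\leq\delta$, then $\|\Op(a)v\|_2\ll\delta^{1-\eta}$.
\end{lemma}

\begin{proof}
Use Fermi coordinates $(x,y)\in\R^2$, in which the metric is $dy^2+\cosh^2y\,dx^2$ and $\beta=[-l,l]\times\{0\}$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$ and have small support, and put $w=\chi(hD_x)v$. Translations in $x$ are isometries, so
\[w_{yy}+\tanh y\,w_y+m\,w_{xx}+\left(\tfrac14+t^2\right)w=0,\qquad m=\cosh^{-2}y.\]
For fixed $y\in[-1,1]$ and $2\leq K\ll\log t$, let $\|\cdot\|_K$ be the norm of $L^2(e^{-2K|x|}dx)$.

A multiplier such as $\chi(hD_x)$ is convolution with a Schwartz kernel rescaled to width $h$. By \eqref{crude} we may truncate the kernel to $|x|\leq h^{1/2}$ with error $O(h^\infty)$, and over this distance $e^{-K|x|}$ changes by a factor of at most $2$. Now $hw_x$ is the convolution of $w$ with such a kernel, whose $L^1$ norm is at most $\frac14$ if the support of $\chi$ is small enough. By Young's inequality, $\|hw_x\|_K\leq\frac12\|w\|_K+O(h^\infty)$. Hence the energy
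\[E_K(y):=\|hw_y\|_K^2+\left(1+\tfrac14h^2\right)\|w\|_K^2-m\|hw_x\|_K^2+h^2\]
is comparable to $\|hw_y\|_K^2+\|w\|_K^2+h^2$. The equation for $w$ gives
\[E_K'(y)=-2\tanh y\,\|hw_y\|_K^2-m'\|hw_x\|_K^2-2mh^2\real\int(w_x\overline{w}_y)_x\,e^{-2K|x|}\,dx.\]
After an integration by parts, we find that $|E_K'|\ll KE_K$.

For $K=2$ this and \eqref{crude} give $E_2(0)\ll\int_{-1}^1E_2(y)\,dy\ll1$. For general $K$ we split the integral defining $E_K(0)$ at $|x|=l/2$. The hypothesis controls the inner part, and we get
\[E_K(0)\ll\delta^2+e^{-(K-2)l}E_2(0).\]
Take $K=2+\frac2l\log\frac1\delta$, so that $E_K(0)\ll\delta^2$. By Gronwall's inequality, the integral of $|w|^2$ over the square $|x|,|y|<\rho$ is
\[\ll e^{O(K\rho)}\delta^2\ll\delta^{2-2\eta},\]
if $\rho$ is small in terms of $l$ and $\eta$. Let $a$ be supported over this square, in a small neighborhood of the unit conormal $dy$ at the origin, and nonzero at that covector. Then $\Op(a)v=\Op(a)w+O(h^\infty)$, and the lemma follows.
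\end{proof}

\begin{proof}[Proof of Corollary 1]
On $\beta$, the Cauchy data of $u+u\circ r$ are $(2u,0)$ and those of $u-u\circ r$ are $(0,2\partial_nu)$. If either inequality fails, Lemma 6 with $\delta=2(\log t)^{-4}$ and $\eta=\frac1{200}$ gives
\[\|\Op(a)(u\circ r\pm u)\|_2\ll(\log t)^{-3.98}\]
for one of the signs. For large $t$ this contradicts the Main Theorem with $g_0=r$ and $M=3.97$.
\end{proof}

For curved arcs we use the description of the semiclassical wavefront set by an FBI transform with a general phase; see \cite{Sj} and \cite{HS}. Let $\varphi(s,b)$ be holomorphic near $(s_0,b_0)\in\C\times\R$, and suppose that at this point
\begin{equation}\label{fbi}
\zeta_0:=-\varphi_b\in\R,\qquad\imag\varphi_{bb}>0,\qquad\varphi_{sb}\neq0.
\end{equation}
Let $\Phi(s)$ be the maximum of $-\imag\varphi(s,b)$ over real $b$ near $b_0$. Let $q$ be holomorphic and nonzero at $(s_0,b_0)$, let $\chi$ be a cutoff to a small neighborhood of $b_0$, and let $D$ be a sequence of distributions of polynomial size in $t$ in a fixed Sobolev space. If
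\[e^{-t\Phi(s)}\int e^{it\varphi(s,b)}q(s,b)\chi(b)\,D(db)=O(h^\infty)\]
uniformly for $s$ near $s_0$, then $(b_0,\zeta_0)$ is not in the semiclassical wavefront set of $D$.

\begin{proof}[Proof of Corollary 2]
Let $B(z,b)$ be the logarithm of the Poisson kernel. By Helgason's theorem \cite{Hel},
\begin{equation}\label{poisson}
u(z)=\int_{\partial\HH}e^{(\frac12+it)B(z,b)}\,D(db)
\end{equation}
for a distribution $D$ on the circle. The $n$-th Fourier coefficient of $D$ can be read off from that of $u$ on circles of radius $O(\log(t+|n|))$, where the radial equation has reached its asymptotic regime. With \eqref{crude}, this shows that it is $\ll(t+|n|)^{O(1)}$. So $D$ has polynomial size.

Parametrize $C$ by arc length as $z(s)$, and put $f(s)=u(z(s))$ and $\varphi(s,b)=B(z(s),b)$. By \eqref{poisson}, $f$ extends holomorphically to a fixed complex neighborhood of the parameter interval, where $|f|\leq e^{O(t)}$. Given the lower bound, Jensen's formula therefore bounds the number of zeros by $O(t)$, as in \cite{TZ1}. For a geodesic arc the lower bound follows from Corollary 1.

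Assume then that the geodesic curvature $k_C$ is nonzero at an interior parameter $s_1$, and that $\|u\|_{L^2(C)}<e^{-ct}$ along a sequence with $t\to\infty$. By \eqref{crude} we have $|f|\leq e^{-ct/2}$ on the real interval for large $t$. By the two-constants theorem, $|f|\leq e^{-ct/4}$ on some fixed complex disc about $s_1$.

The gradient of $B(\cdot,b)$ is the unit vector field pointing towards $b$. So $\varphi_s=\cos\alpha$, where $\alpha(s,b)$ is the angle from this field to $z'(s)$. There is a unique $b_1$ with $\alpha(s_1,b_1)=0$. At this point $\alpha_b\neq0$ and $\alpha_s=\pm k_C$. Put $s_0=s_1-i\tau$ with $\tau>0$ small. Then
\[-\imag\varphi(s_0,b)=\tau\cos\alpha(s_1,b)+O(\tau^3)\]
in $C^2$ as a function of $b$. Hence this function has a unique global maximum, which is positive and nondegenerate, at a point $b_0=b_1+O(\tau^2)$. Moreover
\[\varphi_{sb}(s_0,b_0)=-\alpha_b\sin\alpha=\pm i\tau k_C\,\alpha_b(s_1,b_1)+O(\tau^2)\neq0.\]
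So \eqref{fbi} holds. For $s$ near $s_0$, the function $e^{-t\Phi(s)}f(s)$ is exponentially small, and so is the contribution to it of those $b$ in \eqref{poisson} which are away from $b_0$. Thus $(b_0,\zeta_0)$ is not in the wavefront set of $D$.

By \eqref{poisson}, the wavefront set of $u$ consists of covectors $d_zB(z,b)$ for which $(b,-\partial_bB(z,b))$ is in the wavefront set of $D$. Such a covector determines $b$, and $\partial_bB(\cdot,b_0)$ takes every real value. So some point of $S^*\HH$ is not in the wavefront set of $u$, which contradicts \eqref{full}.

The last assertion of the corollary follows, since infinitely many eigenfunctions vanish on any mirror.
\end{proof}

Apart from \eqref{crude}, the proofs use no property of the eigenfunctions other than \eqref{full}. They therefore apply to any lattice and any family of eigenfunctions for which these two statements are known. We expect that $(\log t)^{-4}$ in Corollary 1 can be replaced by a positive constant, and that the same is true on curved arcs, as Bourgain and Rudnick \cite{BR2} proved for curves of nonvanishing curvature on the two-torus. We have proved neither statement. For geodesics our method would require a spectral gap for the pseudogroup of Proposition 1 in place of Lemma 5.

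\end{document}
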